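\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\EMPH}[1]{\textbf{\emph{#1}}}
\newcommand{\Ghat}{\widehat{G}}

\title{Balanced Cuts in Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe a deterministic algorithm that finds, for every $k$, a cheapest cut with exactly $k$ vertices on one side, in any $n$-vertex graph that excludes a fixed minor. The graph may be directed and may have arbitrary non-negative edge costs. The running time is $2^{O(\log^{15}n)}$. The algorithm solves edge expansion, uniform sparsest cut, small-set expansion, minimum bisection, and densest $k$-subgraph exactly. Thus, none of these problems is NP-hard on any proper minor-closed class, unless all of NP can be solved in quasi-polynomial time.

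Our main tool is a procedure that selects one set of edges from each homology class, using neither an embedding nor a dual graph. We also prove that the running time cannot be made polynomial unless $\mathrm{FPT}=\mathrm{W}[1]$. This holds even for edge expansion, which is polynomial on surfaces, in graphs that become planar after deleting two vertices.
\end{abstract}

\section{Introduction}

Most applications of graph partitioning need a cut that is both cheap and balanced. The basic object behind such problems is the \emph{isoperimetric profile}, which lists for each $k$ the minimum cost of separating exactly $k$ vertices from the rest. The profile determines the minimum bisection, the edge expansion, the uniform sparsest cut, and the expansion of small sets. Computing it is NP-hard in general graphs~\cite{GJS}.

Exact algorithms for cuts in planar and surface graphs usually rest on duality. A cut becomes a family of cycles in the dual graph, and cycles can be assembled from paths. Chambers, Erickson, Fox, and Nayyeri~\cite{CEFN} compute minimum cuts on surfaces in this way, by keeping one cheapest cycle in each homology class. There are two obstacles to using this method for balanced cuts in graphs with a forbidden minor. First, these graphs have no duals. This loss can be decisive; the maximum cut problem is polynomial in planar graphs but NP-hard after adding one vertex~\cite{Bar}. Second, the cheapest member of a homology class may be the wrong one to keep. It may collide with another part of the cut, and resolving the collision changes the sizes of the two sides.

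This paper overcomes both obstacles. We compute the entire isoperimetric profile of an $H$-minor-free graph in quasi-polynomial time, for every fixed graph $H$. Our algorithm never decides which of two homologous sets of edges is better. Instead, given polylogarithmically many such pairs, it finds \emph{one} combination of choices that occurs in no optimal cut. A lemma from learning theory turns this weak ability into a short list of ways to make all choices at once, one of which is correct.

\subsection{Past results}

\subsubsection*{Planar and surface graphs}

The \EMPH{edge expansion} of a graph is the minimum, over all cuts, of the number of cut edges divided by the number of vertices on the smaller side. Park and Phillips~\cite{PP} compute it in planar graphs in polynomial time, and Abboud, Cohen-Addad, and Klein~\cite{ACK} give a faster algorithm. Patel~\cite{Pat} obtains polynomial time on every fixed orientable surface. These algorithms exploit the form of the objective, and they do not find cuts with a prescribed side size.

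Papadimitriou and Sideri~\cite{PS} compute minimum bisections of grid graphs without holes, and Fox, Klein, and Mozes~\cite{FKM} give a bicriteria approximation scheme for planar graphs. The published literature lists the exact complexity of minimum bisection~\cite{HKS} and of densest $k$-subgraph~\cite{CP} as open in planar graphs.

\subsubsection*{Forbidden minors}

Klein, Plotkin, and Rao~\cite{KPR} approximate the uniform sparsest cut within a constant factor in $H$-minor-free graphs. R\"acke~\cite{Rac} approximates minimum bisection within $O(\log n)$ in all graphs. Minimum bisection is also fixed-parameter tractable in the size of the cut~\cite{CLPPS}, now with single-exponential dependence~\cite{AKW,Kum}. To our knowledge, the best previous exact bound for these problems on an arbitrary proper minor-closed class is $2^{O(\sqrt n)}$, from separators~\cite{AST} and dynamic programming~\cite{JKLS}.

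\subsubsection*{Sources of our techniques}

We phrase cuts as closed sets, following Picard~\cite{Pic}. Our signatures are modeled on the homology signatures of Chambers et al.~\cite{CEFN}. Lemma~\ref{L:predict} and its corollary are the disambiguation argument of Alon, Hanneke, Holzman, and Moran~\cite{AHHM}; we include the proof because we need it as an algorithm. The idea of exploiting a single excluded answer to several questions also appears in the theory of approximable sets~\cite{BKS}.

\subsection{New results and organization}

Our algorithm is recursive. It lists quasi-polynomially many balanced separators, with a side specified for each separator vertex, so that every optimal cut agrees with some member of the list.

In Section~\ref{S:cells}, we use the graph minor structure theorem to show that the relevant cuts can be assembled from fragments in few homology classes. In Section~\ref{S:patterns}, we prove an exchange lemma that excludes one combination of boundary conditions on a family of disjoint regions. In Section~\ref{S:algorithm}, we use this lemma to keep one fragment per homology class, and we complete the algorithm (Theorem~\ref{T:main}). Finally, in Section~\ref{S:hard}, we prove the lower bound for edge expansion (Theorem~\ref{T:hard}). We have made no attempt to optimize the exponent~$15$.

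\section{Notation and Terminology}

\subsection{Minors and surfaces}

Throughout, $H$ is a fixed graph, and all hidden constants may depend on $H$. We may assume that $H$ is a clique with at least four vertices. Minors, adjacency, and connectivity in a directed graph refer to the underlying undirected graph. An arc \EMPH{leaves} a vertex set if only its tail is in the set, and \EMPH{enters} the set if only its head is.

Surfaces need not be orientable. The \EMPH{genus} of a surface is the largest number of disjoint simple closed curves whose union does not separate it. We use three standard facts.
\begin{enumerate}
\item[(F1)] Simple graphs excluding a fixed minor have bounded average degree~\cite{Mad}. Thus, a greedy algorithm finds an independent set containing a constant fraction of their vertices.
\item[(F2)] The treewidth of a connected graph is bounded by a function of its genus and diameter~\cite{Epp}.
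\item[(F3)] A graph of treewidth $t$ with non-negative vertex masses has at most $t+1$ vertices whose deletion leaves components with at most half the total mass. By recursion, the vertices of a graph of bounded treewidth and degree can be ordered so that $O(\log n)$ edges have exactly one end in any given prefix.
\end{enumerate}

We use the structure theorem of Robertson and Seymour~\cite{RS} in the form given by Diestel et al.~\cite{DKMW}. The algorithm is due to Grohe, Kawarabayashi, and Reed~\cite{GKR}.

\begin{theorem}[\cite{RS,DKMW,GKR}]\label{T:structure}
There are a constant $h$ and a polynomial-time algorithm that computes, for any $H$-minor-free graph $G$, a rooted tree decomposition in which adjacent bags share at most $h$ vertices. For each bag $B$, it also computes a set $A\subseteq B$ of at most $h$ apices, and graphs $G_0,\dots,G_q$ with $q\le h$, whose union has vertex set $B\setminus A$ and contains $G[B\setminus A]$, with the following properties.
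\begin{enumerate}
\item[(a)] $G_0$ is embedded on a surface of genus at most $h$.
\item[(b)] The \EMPH{vortices} $G_1,\dots,G_q$ are disjoint and correspond to disjoint closed disks in the surface. The disk of $G_i$ meets $G_0$ exactly in the vertices $u_1,\dots,u_m$ common to $G_0$ and $G_i$, which lie in this order on its boundary. The graph $G_i$ has a path decomposition $Q_1,\dots,Q_m$ with $u_j\in Q_j$ and $|Q_j|\le h$.
\item[(c)] For each child $B'$ of $B$, the set $(B\cap B')\setminus A$ is contained in one of the following: a bag $Q_j$ of a vortex, a vertex or edge of $G_0$, or the corners of a triangular face of $G_0$ that contains no vortex disk.
\end{enumerate}
\end{theorem}

Conversely, for each $h$, the graphs $G_0\cup\dots\cup G_q$ satisfying (a) and (b) exclude a fixed clique minor~\cite{JW}. Gluing graphs along cliques creates no larger clique minor.

\subsection{Cuts and closed sets}\label{SS:closed}

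A vertex set in a directed graph is \EMPH{closed} if no arc leaves it. An \EMPH{instance} is a directed graph in which each vertex has an integer weight $w(v)$ and a real cost $c(v)$, and some vertices are \EMPH{pinned} in or out. A set is \EMPH{feasible} if it is closed and respects the pins. A feasible set is \EMPH{optimal} if no feasible set of the same weight is cheaper. The \EMPH{table} of the instance lists an optimal set of each attainable weight.

We break ties by adding $2^i\varepsilon$ to the cost of the $i$th vertex, for a symbolic infinitesimal $\varepsilon$. Thus, distinct sets have distinct costs. Costs are only added, subtracted, and compared.

\begin{lemma}\label{L:reduce}
Let $G$ be an $H$-minor-free graph with integer vertex weights, real numbers $a_v$ on its vertices, and non-negative numbers $b_{uv}$ on its edges. Minimizing
\begin{equation}\label{E:objective}
\sum_{v\in S}a_v-\sum_{uv\in E(G[S])}b_{uv}
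\end{equation}
for each value of $w(S)$ reduces to computing the table of an $H$-minor-free instance of linear size with the same nonzero weights.
\end{lemma}

\begin{proof}
Give each vertex $v$ cost $a_v$. Subdivide each edge $uv$ with a vertex of weight $0$ and cost $-b_{uv}$, with arcs to $u$ and $v$. A closed set can contain this vertex precisely when it contains both $u$ and~$v$.
\end{proof}

If $x$ is the indicator vector of $S$, then an arc $u\to v$ leaves $S$ exactly when $x_u-x_ux_v=1$. Hence \eqref{E:objective} includes the cost of every directed or undirected cut with non-negative edge costs.

The \EMPH{mirror} of an instance reverses the arcs and pins and negates the weights and costs. Its optimal sets are the complements of the original ones. To \EMPH{detach} a pinned vertex, we delete its incident arcs and add the pins that they imply at their other ends; contradictory pins mean that no set is feasible. The table of a disconnected instance is obtained from the tables of its components by the usual knapsack dynamic program.

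\subsection{Homology}

Two sets of arcs $F^0$ and $F^1$ are \EMPH{homologous} if there is an integer \EMPH{potential} $\psi$ on the vertices such that
\[
\psi(v)-\psi(u)=[e\in F^1]-[e\in F^0]\qquad\text{for every arc } e=u\to v.
\]
This is the primal counterpart of integer homology in a dual graph, but it makes sense in any graph. Fix a list of oriented cycles that spans the rational cycle space. The \EMPH{signature} of $F$ records, for each listed cycle, the number of arcs of $F$ traversed forward minus the number traversed backward. Two sets are homologous if and only if their signatures are equal.

\section{Cells and Signatures}\label{S:cells}

Until the end of Section~\ref{S:algorithm}, we fix an $H$-minor-free instance $G$ with $n\ge2$ vertices, and a number $N\ge n+\sum_v|w(v)|$. We call the vertices of $G$ \EMPH{real}. A set is \EMPH{light} if it contains at most $n/2$ real vertices, and \EMPH{heavy} otherwise. We can obtain the table of any light induced subgraph of $G$, with any pins, by a recursive call.

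\subsection{Construction}\label{SS:construct}

Apply Theorem~\ref{T:structure}, and let $B$ be a lowest bag such that the union of the bags in its subtree is heavy. We try every way to pin the apices $A$ of $B$ and the vertices that $B$ shares with its parent, and we detach these vertices. It suffices to solve each of the resulting $O(1)$ instances, so fix one and call it $G$. The components of $G-(B\setminus A)$ are its \EMPH{pieces}. Every piece is light, and its neighborhood is empty or lies in a set described in~(c).

We now add \emph{dummy} vertices. On the boundary of each vortex disk, insert two dummies between every two cyclically consecutive vertices $u_j$, and trace the boundary with a cycle of edges. Place a dummy \EMPH{pole} inside the disk, and join it to the vertices of this cycle by \EMPH{spokes}. Also create a dummy \EMPH{antipole} for each vortex, which is not placed on the surface. With further dummies and edges, extend the embedded graph to a loopless triangulation $T$ of size $O(n)$, keeping the triangular faces in (c) intact. Poles are pinned in, and all other dummies are pinned out.

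A triangle of $T$ is \EMPH{polar} if it has a pole as a corner, and \EMPH{ordinary} otherwise. The \EMPH{frame} of an ordinary triangle consists of its three corners. The frame of a polar triangle between $u_j$ and $u_{j+1}$ consists of its corners, the antipole, and the bag $Q_j$. The \EMPH{port} of a spoke is the intersection of its two incident frames; the port of any other edge of $T$ consists of its endpoints. The definition of path decomposition gives the following property.
\begin{enumerate}
\item[$(*)$] The triangles whose frames contain a vertex $v$ are connected to each other across edges whose ports contain $v$.
\end{enumerate}

For each triangle, join every pair of vertices in its frame by a new edge, called a \EMPH{link}. Different triangles get different links, even for the same pair. Assign each arc of $G[B\setminus A]$ to one triangle whose frame contains both its ends. Assign each piece, with its incident arcs, to one triangle whose frame contains its neighborhood. If the piece has no neighbors, attach it to that frame by a link. Let $\Ghat$ consist of $G$, the dummies, and the links.

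Finally, let $D$ be the directed graph obtained from $\Ghat$ by replacing each link $ab$ with a new vertex, pinned in, that has arcs from $a$ and $b$. All new vertices have weight and cost zero. They impose no constraints, so we identify the feasible sets of $G$ and $D$.

The \EMPH{cell} $D_f$ consists of everything assigned to triangle $f$, including its frame and its links. Cells are connected, they partition the arcs of $D$, and they meet only in their frames. The graph $D$ is connected and has size $O(n)$. It also excludes a fixed minor. Indeed, $\Ghat$ without its pieces satisfies (a) and (b) with a larger constant, and each piece is an $H$-minor-free graph attached to a clique of bounded size.

\subsection{Thin signatures}

For each edge of $T$ and each pair $a,b$ in its port, the two links $ab$ in the incident cells form a cycle, which we call a \EMPH{digon}.

\begin{lemma}\label{L:span}
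The digons and the cycles within single cells span a subspace of codimension at most $2h$ in the cycle space of $D$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a rational function on the arcs whose signed sum around each of these cycles is zero. On each cell $D_f$, it is the difference function of a potential $\psi_f$. For an edge $ab$ of $T$, both incident cells give the same value $\psi_f(b)-\psi_f(a)$. These values form a $1$-cocycle on $T$.

The first cohomology group of the surface has dimension at most $2h$. So at most $2h$ linear conditions on $\varphi$ ensure that this cocycle comes from a potential $\psi$ on $T$. In that case, shift each $\psi_f$ to agree with $\psi$ on the corners of $f$. The digons force adjacent cells to agree on their entire port. By $(*)$, the functions $\psi_f$ combine into one potential on $D$, so $\varphi$ sums to zero around every cycle.
\end{proof}

We define signatures using a cycle basis of each cell, all digons, and at most $2h$ further cycles found by linear algebra.

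\begin{lemma}\label{L:thin}
Let $Y$ be a vertex set of $D$ that no arc enters. The cells can be ordered so that, for every interval of consecutive cells, the arcs in those cells that leave $Y$ have a signature with $O(\log n)$ nonzero entries.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the spanning subgraph of the dual of $T$ whose edges are dual to the spokes and to the edges with exactly one end in $Y$. Its maximum degree is at most $3$, and every ordinary triangle has degree $0$ or $2$. Components without polar triangles are isolated vertices or cycles.

In the other components, suppress the ordinary triangles, and then add each pole as a vertex adjacent to its triangles. The resulting graph is embedded on the same surface and is dominated by at most $h$ vertices, so its components have diameter at most $3h$. By (F2), $\Gamma$ has bounded treewidth. Order its vertices by (F3). Then $O(\log n)$ edges of $\Gamma$ have exactly one end in any given interval.

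The indicator of the arcs leaving $Y$ is the difference function of the potential $-1_Y$. Its restriction to an interval of cells therefore sums to zero around every cycle within a cell. It sums to zero around a digon on $a,b$, unless exactly one of the two cells is in the interval and exactly one of $a,b$ is in $Y$. In that case the digon belongs to an edge of $\Gamma$ with exactly one end in the interval. Each such edge has $O(1)$ digons.
\end{proof}

Call a signature \EMPH{thin} if it satisfies the bound of Lemma~\ref{L:thin}, possibly after adding the signature of one arc. Signatures have $O(n)$ entries of magnitude $O(n)$, so there are $2^{O(\log^2N)}$ thin signatures.

\subsection{Monochromatic separators}

A vertex set $S$ colors each vertex in or out. A \EMPH{monochromatic component} of a graph is a component of the subgraph induced by one color.

\begin{lemma}\label{L:separator}
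For every feasible set $S$, there are $O(1)$ monochromatic components of $\Ghat$ whose deletion leaves only light components.
\end{lemma}

\begin{proof}
First delete the monochromatic components of all poles and antipoles. Every other vertex in a polar frame is linked to both a pole and an antipole, so this deletes all polar frames. The pieces in polar cells are now cut off.

The edges of $T$ with ends of different colors are dual to disjoint simple closed curves. The regions between these curves correspond to the monochromatic components of $T$. Let $\Lambda$ be the graph with a node for each region and an edge for each curve. The curves outside a spanning tree of $\Lambda$ do not separate the surface, so there are at most $h$ of them. Thus, $\Lambda$ has treewidth at most $h+1$.

The corners of any triangle lie in one region or in two adjacent regions. For each piece in an ordinary cell, add a node to $\Lambda$ adjacent to those regions. The treewidth is now at most $h+2$. Give each node mass equal to its number of real vertices, and apply (F3). Replace any piece in the separator by its one or two neighbors; this is safe because pieces are light. Finally, delete the monochromatic components of $\Ghat$ that contain the chosen regions.
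\end{proof}

\section{Forbidden Patterns}\label{S:patterns}

\subsection{From forbidden patterns to short lists}

Consider a family of \EMPH{admissible} partial assignments to $m\ge2$ Boolean variables. Assume that restrictions of admissible assignments are admissible, and that every set of $d$ variables has at least one inadmissible assignment.

\begin{lemma}[after Alon et al.~\cite{AHHM}]\label{L:predict}
There is a rule that predicts a value for every unassigned variable from an admissible assignment, with the following property. Suppose we start with the empty assignment and repeatedly assign one variable contrary to its current prediction. Then we can remain admissible for at most $d\log_2m$ steps. Each prediction uses $m^{O(d)}$ admissibility tests.
\end{lemma}

\begin{proof}
Let $s(\pi)$ count the sets $U$ of unassigned variables such that every extension of $\pi$ to $U$ is admissible. Initially $s\le m^d$, and $s(\pi)\ge1$ whenever $\pi$ is admissible. Let $\pi_0$ and $\pi_1$ be the extensions of $\pi$ to a variable $x$. A set $U$ counted for either of them is counted for $\pi$. If $U$ is counted for both, then $U\cup\{x\}$ is also counted for $\pi$. Hence $s(\pi)\ge s(\pi_0)+s(\pi_1)$. Predict the value with the larger count, preferring $0$ in a tie. Every contrary step at least halves $s$.
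\end{proof}

\begin{corollary}\label{C:list}
We can list $2^{O(d\log^2m)}$ total assignments so that every admissible partial assignment extends to one of them. This requires $2^{O(d\log^2m)}$ time and admissibility tests.
\end{corollary}

\begin{proof}
Complete each admissible assignment of at most $d\log_2m$ variables by its predictions. Given any admissible $\alpha$, start with the empty assignment and copy values of $\alpha$ that are currently mispredicted, until none remain. The result has at most $d\log_2m$ variables, and its completion extends~$\alpha$.
\end{proof}

\subsection{Forcing a zero sum}

In the next lemma, vectors are pairs consisting of an integer weight and a cost. A vector is \EMPH{good} if its weight is zero and its cost is non-positive.

\begin{lemma}\label{L:force}
There is a number $\ell=O(\log^3N)$ with the following property. For $1\le j\le\ell$, let $P_j^0$ and $P_j^1$ be non-empty sets of at most $2N+1$ vectors with weights in $[-N,N]$. In $2^{O(\log^3N)}$ time we can find $\sigma\in\{0,1\}^\ell$ such that, for every choice of $x_j\in P_j^{\sigma_j}$, there are a non-empty index set $I$ and vectors $y_j\in P_j^{1-\sigma_j}$ for which $\sum_{j\in I}(y_j-x_j)$ is good.
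\end{lemma}

\begin{proof}
Create a variable for each triple $(j,p^0,p^1)$ with $p^0\in P_j^0$ and $p^1\in P_j^1$. Assigning it the value $b$ selects the vector $p^{1-b}-p^b$. A partial assignment is admissible if no non-empty subfamily of its selected vectors has a good sum.

For a suitable $d=O(\log N)$, any $d$ differences $p^1-p^0$ have two distinct subfamilies of equal total weight. Subtracting gives a non-trivial signed sum of weight zero. Either this sum or its negation is good, so some assignment to these variables is inadmissible. Thus Lemma~\ref{L:predict} applies, with a bound of $O(\log^2N)$ steps.

Given an admissible $\pi$, arrange its predictions for index $j$ in a matrix with rows $P_j^0$ and columns $P_j^1$. Define the \emph{default} for $j$ to be $0$ if some row is all zero, and $1$ otherwise. In the first case every column contains a $0$; in the second case every row contains a $1$. So if $b$ is not the default, then for every $x\in P_j^b$ there is a variable $(j,p^0,p^1)$ with $p^b=x$ whose prediction is not $b$.

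Suppose $\sigma$ fails, as witnessed by vectors $x_j$. Start with $\pi$ empty and scan $j=1,\dots,\ell$. Whenever $\sigma_j$ differs from the default, take such a variable for $b=\sigma_j$ and $x=x_j$, and assign it $\sigma_j$. The witness property keeps $\pi$ admissible, so the final $\pi$ has $O(\log^2N)$ variables. Moreover, this $\pi$ determines $\sigma$, because we can replay the scan. There are only $2^{O(\log^3N)}$ such assignments, which is less than $2^\ell$ for a suitable $\ell$. We replay all of them and output a pattern that never arises.
\end{proof}

\subsection{The exchange lemma}

Fix a \EMPH{root} vertex $r$ of $\Ghat$. For an optimal set $S$ containing $r$, the \EMPH{mainland} $K$ is the component of $D[S]$ that contains $r$, and the \EMPH{lakes} are the components of $D-K$. No arc leaves $K$, because $S$ is closed; hence no arc enters a lake. The arcs entering $K$ are \EMPH{shore arcs}. Their tails lie outside $S$.

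A vertex set $R$ is \EMPH{low} for $S$ if every arc leaving $R$ is a shore arc, and \EMPH{high} for $S$ if every arc entering $R$ is a shore arc.

\begin{lemma}\label{L:exchange}
There is a number $\rho=O(\log^4N)$ with the following property. Let $R_1,\dots,R_\rho$ be pairwise disjoint and non-adjacent vertex sets in $D$, each of which avoids $r$ and has an entering arc. We can label each set ``low'' or ``high'' so that no optimal set containing $r$ satisfies all the labels. This takes $2^{O(\log^3N)}$ time and $N^{O(1)}$ recursive calls.
\end{lemma}

\begin{proof}
At most one of the sets is heavy; we label it arbitrarily and ignore it. A \emph{state} of $R=R_j$ is a feasible set of $D[R]$. A \emph{low state} contains no tail of an arc leaving $R$. A \emph{high state} contains the head of every arc entering $R$, and also the tail of some arc leaving $R$. No state has both types.

If $R$ is low for $S$, then $S\cap R$ is a low state. If $R$ is high for $S$, then $S\cap R$ is a high state. To see the latter, follow a path within $K$ from the head of an entering arc to $r$. The path exits $R$ along an arc with both ends in $S$. This is not a shore arc, so it is an arc leaving $R$.

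Suppose $R$ is low or high for $S$. Let $X=S\cap R$, and let $X'$ be any state of the opposite type. We claim that $S$ remains feasible if we replace $X$ with either $X\cup X'$ or $X\cap X'$. Both are states, so we need only check arcs with one end in $R$.
\begin{itemize}
\item Suppose $R$ is low. Every leaving arc has its head in $S$. An entering arc whose tail is in $S$ has its head in $X$, and also in $X'$.
\item Suppose $R$ is high. Every entering arc has its tail outside $S$. A leaving arc whose tail is in $X\cup X'$ has its tail in $X$, and hence its head in $S$.
\end{itemize}
Because the sets $R_j$ are non-adjacent, we can make such replacements in them independently.

For each $j$, we compute the cheapest low state and the cheapest high state of every weight. This requires recursive calls with additional pins; for high states we try each choice of the required tail. Let $P_j^0$ and $P_j^1$ be the resulting sets of weight-cost vectors. If one of them is empty, the corresponding label is already impossible. Otherwise, form $\lceil\log_2(N+2)\rceil$ blocks of $\ell$ indices, and label each block by Lemma~\ref{L:force}.

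Suppose an optimal set $S$ satisfies all the labels. Each state $S\cap R_j$ costs at least as much as the tabulated state of the same type and weight. So in block $i$, Lemma~\ref{L:force} gives a non-empty family of these states, with union $X_i$, and states of the opposite types, with union $X'_i$, such that
\[
w(X'_i)=w(X_i)\qquad\text{and}\qquad c(X'_i)<c(X_i).
\]
The inequality is strict because the two unions differ, necessarily at a real vertex.

Let $a_i=w(X'_i\setminus X_i)$. Replacing $X_i$ with $X_i\cup X'_i$ changes the weight of $S$ by $a_i$, and replacing it with $X_i\cap X'_i$ changes the weight by $-a_i$. The two changes in cost have negative sum. Since $\sum_i|a_i|\le N$, two distinct sets of blocks have equal sums, so $\sum_i\epsilon_ia_i=0$ for some nonzero vector $\epsilon$ with entries in $\{-1,0,1\}$.

Form $S'$ by taking the union where $\epsilon_i=1$ and the intersection where $\epsilon_i=-1$. Form $S''$ with the opposite choices. Both sets are feasible and have weight $w(S)$, but $c(S')+c(S'')<2c(S)$. This contradicts the optimality of $S$.
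\end{proof}

\section{Finding the Lakes}\label{S:algorithm}

We keep the root $r$ fixed, and $S$ ranges over the optimal sets that contain it.

\subsection{One set per homology class}

Order the arcs of $D$ arbitrarily. A shore arc is \EMPH{genuine} unless it is the first arc leaving its lake. A set of arcs is genuine if all its members are. Each lake is attached to the mainland by its first arc, so \emph{deleting all genuine arcs leaves $D$ connected}.

A \EMPH{question} is a pair $(F^0,F^1)$ of distinct homologous sets of arcs. At most one member of a question is genuine; otherwise its potential would be constant on a connected spanning subgraph.

\begin{lemma}\label{L:refute}
There is a number $d=O(\log^9N)$ such that, given any $d$ questions, we can choose one member of each so that the chosen sets are not all genuine for any $S$. This takes polynomial time and at most one application of Lemma~\ref{L:exchange}.
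\end{lemma}

\begin{proof}
Let $\psi_j$ be the potential of question $j$, normalized so that $\psi_j(r)=0$. Its values have magnitude $O(N)$. A \emph{side} of this question is a set $\{v\mid\psi_j(v)\ge a\}$ or $\{v\mid\psi_j(v)\le a\}$. The arcs entering a side lie in one member of the question, and the arcs leaving it lie in the other.

A \emph{region} is a component of an intersection of sides of distinct questions. For those questions, one choice of members covers every arc entering the region, and the opposite choice covers every arc leaving it. We construct $\rho'=O(\rho)$ disjoint regions avoiding $r$, using disjoint sets of questions. We maintain the invariant that every unused potential is constant on each region built so far.

To build the next region, take $t=O(\rho'\log N)$ unused questions. The $2^t$ subset sums of their potentials have only $O(tN)^{\rho'}<2^t$ possible restrictions to the earlier regions. So some non-trivial combination $\Psi=\sum_j\epsilon_j\psi_j$, with $\epsilon_j\in\{-1,0,1\}$, vanishes on all earlier regions. It also vanishes at $r$.

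Suppose $\Psi$ is identically zero. Choose $F_j^1$ when $\epsilon_j=1$ and $F_j^0$ when $\epsilon_j=-1$. The chosen members of these questions have the same union as the unchosen members. If the chosen ones were all genuine, some question would have two genuine members. So in this case we are done.

Otherwise, after negating $\epsilon$ if necessary, there is a vertex $v$ with $\Psi(v)>0$. The set
\[
\bigcap_{j:\,\epsilon_j\ne0}\{u\mid \epsilon_j\psi_j(u)\ge\epsilon_j\psi_j(v)\}
\]
contains $v$. Since $\Psi$ is positive on this set, it avoids $r$ and all earlier regions. While some unused potential is non-constant on the current set, split the set into two non-empty parts by a threshold of that potential, and keep the smaller part. This uses $O(\log N)$ more questions. Any component of the final set is the next region. In total we use $O(\rho^2\log N)$ questions.

If some region has no entering arc, choose the members that cover its leaving arcs. These cannot all be genuine, because their deletion disconnects $D$. Otherwise, consider the adjacency graph of the regions, which is a minor of $D$. For a suitable $\rho'$, fact (F1) gives $\rho$ pairwise non-adjacent regions. Label them by Lemma~\ref{L:exchange}. Choose the members that cover the leaving arcs of each low region and the entering arcs of each high region. In every case, the remaining choices are arbitrary.
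\end{proof}

\begin{lemma}\label{L:prune}
Given a family of $2^{O(\log^2N)}$ sets of arcs, we can list $2^{O(\log^{13}N)}$ subfamilies, each with at most one member in each homology class. For every $S$, some listed subfamily contains all genuine members of the family.
\end{lemma}

\begin{proof}
Regard each question formed from the family as a Boolean variable. For every set of $d$ questions, forbid the assignment computed by Lemma~\ref{L:refute}. Call a partial assignment admissible if it contains no forbidden assignment. For any $S$, choosing the genuine member of every question that has one is admissible. Apply Corollary~\ref{C:list}. For each total assignment, keep the sets that are chosen in all their questions.
\end{proof}

\subsection{Assembling the shores}

A \EMPH{candidate} is a non-empty connected vertex set of $D$ that avoids $r$ and has no entering arc.

\begin{lemma}\label{L:assemble}
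We can list $2^{O(\log^{14}N)}$ families, each with $2^{O(\log^2N)}$ candidates, so that for every $S$, some listed family contains all the lakes.
\end{lemma}

\begin{proof}
First consider a single cell $D_f$. Once the colors of its frame are fixed, $S$ is optimal on the union of its pieces. The pieces are light, so recursive calls give $N^{O(1)}$ possibilities for $S\cap D_f$. Frame vertices are pairwise linked. Therefore $K\cap D_f$ is empty or one component of $D_f[S]$, and each lake meets $D_f$ in nothing or in one component of $D_f-K$. Hence we can list $N^{O(1)}$ sets that include, for every lake and every cell, the arcs of the cell that leave the lake. Add the empty set and every set obtained by omitting one arc.

Starting from this family, we perform $O(\log N)$ rounds. In each round, we form all unions of two members, discard those whose signatures are not thin, and branch on the subfamilies given by Lemma~\ref{L:prune}. Each resulting family has at most one member per thin signature, so its size is $2^{O(\log^2N)}$. There are $2^{O(\log^{14}N)}$ branches in total.

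Fix $S$, and follow a branch in which Lemma~\ref{L:prune} never discards a genuine set. For each lake $Y$, order the cells by Lemma~\ref{L:thin}. The genuine arcs leaving $Y$ in any interval of cells have a thin signature. By induction, after $i$ rounds the family contains this set for every lake and every interval of at most $2^i$ cells. So at the end, it contains the entire shore of each lake, apart from its first arc. For every member $F$ and every arc $e$, we output those components of $D-F-e$ that are candidates.
\end{proof}

\begin{lemma}\label{L:disjoint}
In Lemma~\ref{L:assemble}, we can require the candidates in each family to be pairwise disjoint.
\end{lemma}

\begin{proof}
Within one family, create a variable for each pair of distinct intersecting candidates. At most one member of each pair is a lake. Given any $\rho$ pairs, we show how to choose one member of each so that the chosen candidates cannot all be lakes.

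Suppose members of two different pairs intersect. If they are distinct, choose both. If they are equal, choose this set in one pair and its partner in the other. Either way, we have chosen two distinct intersecting sets.

Otherwise, the unions of the pairs are disjoint. They have no entering arcs, so they are also non-adjacent. Write each pair as $Y,Y'$ with $R=Y\setminus Y'$ non-empty. Every arc leaving $R$ leaves $Y$, and every arc entering $R$ leaves $Y'$. Some arc enters $R$, because $Y$ is connected and meets $Y'$. Thus $R$ is low if $Y$ is a lake, and high if $Y'$ is a lake. Lemma~\ref{L:exchange} supplies the required choice.

Now apply Corollary~\ref{C:list} exactly as in Lemma~\ref{L:prune}. The number of families grows by a factor of $2^{O(\log^8N)}$.
\end{proof}

\begin{corollary}\label{C:core}
We can list $2^{O(\log^{14}N)}$ sets of real vertices such that, for every $S$, some listed set $C$ satisfies $C\subseteq K$, and every heavy component of $G-C$ avoids $K$.
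\end{corollary}

\begin{proof}
For each family in Lemma~\ref{L:disjoint}, list the set of real vertices outside all its candidates. Do the same after omitting the heavy candidate, if there is one. For the correct family and the correct option, the retained candidates include all lakes, and a retained heavy candidate is a lake. Disjoint candidates are non-adjacent, so each component of $G-C$ lies in one retained candidate.
\end{proof}

\subsection{Summing up}

\begin{theorem}\label{T:main}
Fix a graph $H$. Given an $H$-minor-free instance with $n$ vertices, we can deterministically compute a cheapest feasible set of every attainable weight in $2^{O(\log^{15}N)}$ time, where $N=n+\sum_v|w(v)|$.
\end{theorem}

\begin{proof}
Instances with at most one vertex are trivial. Otherwise, consider each of the $O(1)$ instances in Section~\ref{SS:construct}. Apply Corollary~\ref{C:core} with every root in $\Ghat$, and mark the listed sets ``in''. Do the same for the mirror instance, using the same graph $\Ghat$ with the pins of its dummies reversed, and mark those sets ``out''.

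For every tuple of $O(1)$ listed sets, pin their vertices as marked and detach them. If the pins are consistent and all remaining components are light, solve the components recursively and combine their tables. For each weight, return the cheapest set found. Every set found is feasible.

Let $S$ be optimal, and let $K_1,K_2,\dots$ be the components given by Lemma~\ref{L:separator}. For each $K_i$, Corollary~\ref{C:core} provides a listed set $C_i\subseteq K_i$ whose mark agrees with $S$. A heavy component of $G-\bigcup_iC_i$ would lie in a heavy component of each $G-C_i$. It would therefore avoid every $K_i$, contradicting Lemma~\ref{L:separator}. So the algorithm accepts this tuple and finds $S$.

Each call takes $2^{O(\log^{14}N)}$ time and makes $2^{O(\log^{14}N)}$ recursive calls, including those inside admissibility tests. Every recursive instance is $H$-minor-free and has at most $n/2$ vertices. Thus, the recursion has depth at most $\log_2n$.
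\end{proof}

\begin{corollary}\label{C:profile}
The isoperimetric profile of an $n$-vertex $H$-minor-free graph, directed or undirected, with non-negative edge costs can be computed in $2^{O(\log^{15}n)}$ time. The same bound holds for edge expansion, uniform sparsest cut, small-set expansion, minimum bisection, and densest $k$-subgraph, also with polynomially bounded integer vertex weights.
\end{corollary}

\begin{proof}
Combine Lemma~\ref{L:reduce} with Theorem~\ref{T:main}. The first four problems are read from the profile. For densest $k$-subgraph, set $a_v=0$ and $b_{uv}=1$.
\end{proof}

\begin{corollary}
Unless every problem in NP can be solved in quasi-polynomial time, none of these problems is NP-hard on any minor-closed class other than the class of all graphs.
\end{corollary}

\section{W[1]-Hardness}\label{S:hard}

We now show that the polynomial algorithms for edge expansion on surfaces are unlikely to extend to all proper minor-closed classes. We reduce from the following problem. Each vertex of a $\kappa\times\kappa$ grid is a variable with domain $[s]=\{1,\dots,s\}$, and each grid edge carries an arbitrary binary constraint. Deciding satisfiability is W[1]-hard with parameter $\kappa$, because it includes \textsc{Grid Tiling}~\cite[Chapter~14]{Book}.

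\begin{lemma}\label{L:select}
From such a grid problem, we can construct in polynomial time a planar directed graph $P$ with polynomially bounded integer costs, a threshold $\theta$, and $k=O(\kappa^2)$ disjoint classes of $s$ vertices each. The constraints are satisfiable if and only if some closed set of cost at most $\theta$ contains exactly one vertex from each class.
\end{lemma}

\begin{proof}
Write $\bar x=s+1-x$. Let $J$ be the plane graph obtained by subdividing each grid edge and attaching a pendant edge to each subdivision vertex. Replace each edge of $J$ with an $s\times s$ grid, with two opposite corners pointing toward the ends of the edge. The diagonal through the other two corners is a class. Direct all arcs away from this diagonal.

At each end of the edge, use coordinates in which the near corner is $(1,1)$ and the side $\{(i,1)\}$ faces the next edge of $J$ in clockwise order. If the selected vertex is $(x,\bar x)$, this end has \emph{value} $x$, and the other end has value $\bar x$. The selected vertex reaches $(i,1)$ exactly when $i\le x$, and reaches $(1,j)$ exactly when $j\le\bar x$.

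Consider two clockwise consecutive ends at a vertex of $J$, with values $x$ and $y$. Let $f(x,y)$ be any function whose mixed differences
\[
f(i+1,j+1)-f(i+1,j)-f(i,j+1)+f(i,j)\qquad(1\le i,j<s)
\]
are non-negative. We charge $f(x,y)$ as follows. Place another $s\times s$ grid in the angle between the two ends, with $(1,1)$ pointing toward their common vertex, and with arcs that decrease coordinates. Add arcs from $(i,1)$ at the first end to $(i,s)$ in the new grid, and from $(1,j)$ at the second end to $(s,j)$. These arcs form two parallel bundles without crossings.

Vertex $(i+1,\bar\jmath)$ of the new grid is reached unless $x\le i$ and $y>j$. Give it the mixed difference at $(i,j)$ as its cost. The total cost of the reached vertices has the same mixed differences as $f$, so it differs from $f$ by a function of $x$ plus a function of $y$. We cancel these two terms with costs on the classes. All other costs are zero. Costs outside the classes are non-negative, so a cheapest closed set with a given selection consists of the vertices reached from it.

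At each original grid vertex, list the incident ends clockwise and charge $(x+y-s-1)^2$ for each consecutive pair in the list. These charges vanish exactly when the values alternate between some $x$ and $\bar x$. Each end of an incident edge then encodes the variable through a known bijection.

At each subdivision vertex, let the values be $x,y,z$ in clockwise order, with $z$ on the pendant edge. Let $\phi(x,y)\in\{0,1\}$ indicate that the encoded values violate the constraint. Charge
\[
\phi(x,y)+2xy,\qquad 3s(y+z-s-1)^2,\qquad 2x(z-s-1)
\]
in the three angles. All mixed differences are non-negative. With $\delta=y+z-s-1$, the sum is $\phi(x,y)+2x\delta+3s\delta^2$. It is non-negative, and it is zero exactly when $\delta=0$ and the constraint holds. So we can take $\theta=0$.
\end{proof}

\begin{theorem}\label{T:hard}
Suppose edge expansion can be computed in polynomial time for unweighted graphs that become planar after deleting two vertices. Then $\mathrm{FPT}=\mathrm{W}[1]$. In particular, the same conclusion holds for $K_7$-minor-free graphs.
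\end{theorem}

\begin{proof}
Let $P$ be the graph in Lemma~\ref{L:select}, with $n_0$ vertices. Give each vertex in class $i\in\{0,\dots,k-1\}$ weight $s2^k+2^i$, and give all other vertices weight zero. Let $W$ be the total weight, and let $\tau=ks2^k+2^k-1$. A set of weight $\tau$ contains $k$ class vertices whose powers of two sum to $2^k-1$. This number is not a sum of fewer than $k$ powers of two, so the powers are distinct. Thus $w(S)=\tau$ exactly when $S$ has one vertex from each class.

Let $C=1+|\theta|+\sum_v|c(v)|$ and $p(v)=c(v)+C(\operatorname{outdeg}(v)-\operatorname{indeg}(v))$. Let $\operatorname{cut}(S)$ count the arcs entering or leaving $S$. Then
\[
E(S):=C\operatorname{cut}(S)+p(S)=c(S)+2C\cdot\#\{\text{arcs leaving }S\}.
\]
So $E(S)\ge-C$ always, and $E(S)\le\theta$ exactly when $S$ is closed and $c(S)\le\theta$.

Set $L=2n_0W$ and $\lambda=2CL+\max_v|p(v)|$. Make every arc an undirected edge of cost $C$. Add vertices $a$ and $b$ with weights $L-\tau$ and $L-W+\tau$. Join each vertex $v$ of $P$ to $a$ at cost $\lambda$, and to $b$ at cost $\lambda+p(v)$. Let $q$ be the minimum ratio of the cost of a cut to the weight of its lighter side, and let $q_0=(\lambda n_0+\theta)/L$.

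A cut that does not separate $a$ and $b$ has ratio at least $\lambda/W>q_0$. The cut with side $S\cup\{a\}$ has ratio
\[
\frac{\lambda n_0+E(S)}{L-|w(S)-\tau|}.
\]
If $w(S)\ne\tau$, this is at least $(\lambda n_0-C)/(L-1)>q_0$. Hence $q\le q_0$ if and only if the constraints are satisfiable.

It remains to remove costs and weights. Replace each edge of cost $x$ with $x$ paths of length two, and let $n_1$ be the resulting number of vertices. Note that $q\le n_1$. Attach $Mw(v)$ leaves to each original vertex $v$, where $M=4L^2n_1^2$. The new graph is connected, and deleting $a$ and $b$ makes it planar. Its edge expansion $\eta$ is at most $q/M<1$.

In a cut attaining $\eta$, each leaf lies on the same side as its neighbor, since otherwise moving the leaf would lower the ratio. Let $\mu$ be the smaller of the two original weights on the sides of this cut. The smaller side has at most $M\mu+n_1$ vertices. If $\mu=0$, then $\eta\ge1/n_1>q/M$, which is impossible. So $\eta\ge q\mu/(M\mu+n_1)\ge q/(M+n_1)$. It follows that $|q-M\eta|\le1/(4L^2)$. This determines $q$, which is a fraction with denominator at most $L$.

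The final graph has $2^{O(\kappa^2)}s^{O(1)}$ vertices. A polynomial-time algorithm for $\eta$ would therefore make the grid problem fixed-parameter tractable.
\end{proof}

\end{document}
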